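\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\hd}{\widehat d}
\newcommand{\oG}{\overline G}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Nielsen realisation for special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

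\begin{abstract}
We prove Nielsen realisation for the fundamental group $G$ of any compact special cube complex, with no restriction on the automorphisms involved: every finite extension of $G$ has a cocompact classifying space for proper actions, and is an equivariant coarse retract of a finite-dimensional CAT(0) cube complex. In particular, virtually compact special groups have solvable conjugacy problem and finitely many conjugacy classes of finite subgroups.
\end{abstract}

\maketitle

\section{Introduction}

The right-angled Artin group (RAAG) $A_\Gamma$ of a finite simplicial graph $\Gamma$ is generated by the vertices of $\Gamma$, subject to the relations making adjacent vertices commute. It acts on a CAT(0) cube complex, the universal cover of its Salvetti complex. We will call a group \emph{special} if it embeds into a RAAG so as to act cocompactly on a convex subcomplex. By the work of Haglund--Wise~\cite{HW}, these are the fundamental groups of compact special cube complexes. Up to finite index they include right-angled Coxeter groups and, by Agol's theorem~\cite{Agol}, all cubulated hyperbolic groups.

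\smallskip
The subject of this article is \emph{Nielsen realisation}. Given a finite group $H$ and a homomorphism $\phi\colon H\to\Out(G)$, one asks for a compact aspherical complex with fundamental group $G$, preferably non-positively curved, with an action of $H$ inducing $\phi$. Such a complex is said to \emph{realise} $\phi$. For surface groups one can use a hyperbolic surface (Kerckhoff~\cite{Ker}), for free groups a graph (Culler~\cite{Cul}, Khramtsov~\cite{Khr}, Zimmermann~\cite{Zim}), and for $\Z^n$ a flat torus.

For RAAGs, Hensel--Kielak~\cite{HK} realised every finite subgroup of the group $\mathrm U^0(A_\Gamma)$ of untwisted automorphisms on a compact non-positively curved cube complex of optimal dimension. Bregman--Charney--Vogtmann~\cite{BCV} showed that such a subgroup fixes a point in untwisted outer space. Fioravanti~\cite{Fio} proved that a finite extension of a cocompactly cubulated group is cocompactly cubulated whenever it preserves the coarse median structure, and Fioravanti--Levcovitz--Sageev~\cite{FLS} verified this hypothesis for further families of groups. All of these results exclude \emph{twists}, such as the automorphism $a\mapsto az$ of $\langle a,b\rangle\times\langle z\rangle=F_2\times\Z$.

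Once twists are allowed, two things must be kept in mind. Firstly, the lifts of an action of $H$ to the universal cover form an extension
\[ 1\to G\to \oG\to H\to 1 \]
so $\phi$ has to be induced by an extension. This is automatic when $G$ has trivial centre. Secondly, one cannot hope for a compact non-positively curved cube complex, as the rotation of order three of $\Z^2$ shows (see~\cite{Hag}). We will replace compactness of the cube complex by the following property.

Let $\oG$ act by isometries on a space $W$, and give $\oG$ a word metric. We say that $W$ \emph{coarsely retracts} onto $\oG$ if there are a map $\rho\colon W\to\oG$ and a constant $C$ such that
\[ d(\rho(w),\rho(w'))\leq C\,d(w,w')+C \quad\text{and}\quad d(\rho(\gamma w),\gamma\rho(w))\leq C \]
for all $w,w'\in W$ and $\gamma\in\oG$. Such a map is a coarse left inverse of every orbit map. Our main result is

\begin{theorem*}
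Let $G$ be a special group, let $H$ be finite, and suppose that $\phi\colon H\to\Out(G)$ is induced by an extension $\oG$. Then $\phi$ is realised by
\begin{enumerate}
\item a compact aspherical complex, whose universal cover is a classifying space for proper actions of $\oG$; and by
\item a locally finite, finite-dimensional, non-positively curved cube complex, whose universal cover coarsely retracts onto $\oG$.
\end{enumerate}
\end{theorem*}

When $\phi$ is untwisted (Definition~\ref{dfn: untwisted}) the cube complex we construct is compact, so we recover the known cubical realisations, though without the dimension bound of~\cite{HK}. In general we obtain the following.

\begin{cor*}
Let $\oG$ be a group with a special subgroup of finite index. Then
\begin{enumerate}
\item $\oG$ has finitely many conjugacy classes of finite subgroups;
\item $\oG$ has an equivariant bicombing by fellow-travelling paths of linearly bounded length;
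\item the conjugacy problem in $\oG$ is solvable, also for finite lists of elements;
\item centralisers of finite subsets of $\oG$ are finitely generated and undistorted.
\end{enumerate}
Moreover, the fixed subgroup of any finite group of automorphisms of a special group is undistorted and has a finite classifying space.
\end{cor*}

These are not formal consequences of the corresponding properties of special groups. Solvability of the conjugacy problem can be lost in an extension of index two (Collins--Miller~\cite{CM}); for its study in finite extensions of RAAGs see Crowe~\cite{Cro}. Leary--Nucinkis~\cite{LN} found subgroups of RAAGs which have finite classifying spaces, and yet have finite extensions with infinitely many conjugacy classes of finite subgroups. Fixed subgroups of twists of infinite order need not be finitely generated~\cite{Fio}.

The theorem rests on a rigidity statement of independent interest. Each cubulation of $G$ gives a coarse median $G^3\to G$, and twisting changes it. We show that nothing worse can happen: \emph{the medians coming from any two special cubulations of $G$ differ by an element at bounded distance from one of finitely many abelian subgroups} (Corollary~\ref{cor: medians}).

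Let us also say what is not proved here. We do not obtain a cocompact action of $\oG$ on a CAT(0) space, and we do not know whether one always exists. Nor do we claim that the paths of our bicombing are quasi-geodesics.

\subsection{Outline of the proof}

Conjugating a cubulation $X$ of $G$ by coset representatives gives $n=|H|$ cubulations, and $\oG$ acts on their product. As in~\cite{Fio}, we consider the median subalgebra generated by an orbit. It is the vertex set of a CAT(0) cube complex $W$, an analogue of Guirardel's core~\cite{Gui}. A vertex of $W$ has $n$ coordinates, which we regard as elements of $\oG$. In the untwisted case they stay close to each other. We prove that they always lie close to a single coset of an abelian subgroup. Averaging them in this coset gives the retraction (Section~\ref{sec: part I}), and the nerve of the resulting cover of $W$ leads to the compact complex (Section~\ref{sec: part II}).

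To compare two cubulations we induct on centralisers, since these do not depend on the cubulation. In Section~\ref{sec: coning} we cone off some proper centralisers inside a given one, and obtain a hyperbolic graph in which the intervals of both cubulations are close to geodesics. In Section~\ref{sec: projections} we deduce that the two nearest point projections onto a centraliser differ by a bounded product of elements of certain abelian subgroups. In Section~\ref{sec: compatible} this yields, first, that two coordinates of a vertex of $W$ differ by boundedly many moves along cyclic subgroups, and then that all of these moves commute.

\section{Preliminaries}
\label{sec: prelims}

Throughout, bounds may depend on the groups, subgroups and finite sets fixed in a statement, but never on the points or cosets involved. For variable elements $x,y$ of a group we write $x\approx y$ if $x^{-1}y$ takes only finitely many values. For real numbers the same symbol means that the difference is bounded.

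\subsection{Graphs and RAAGs}

Let $\Gamma$ be a graph with $|\Gamma|$ vertices, and let $A=A_\Gamma$. An induced subgraph $\Delta$ generates a subgroup $A_\Delta$. We write $\lk(\Delta)$ for the subgraph spanned by the vertices adjacent to all of $\Delta$.

We identify $A$ with the vertex set of the universal cover of the Salvetti complex, and write $d$ for the word metric, $[x,y]$ for the set of vertices on geodesics from $x$ to $y$, and $\mu$ for the median. Hyperplanes are labelled by vertices of $\Gamma$, and crossing hyperplanes have adjacent labels. A hyperplane \emph{crosses} a set if it separates two of its points. Intervals, halfspaces and the cosets $aA_\Delta$ are convex.

A non-empty convex set $Y$ has a nearest point projection $\pi_Y\colon A\to Y$. We use the following standard facts (see e.g.~\cite[Section 2]{BHS}).
\begin{enumerate}[i)]
\item A hyperplane separates $\pi_Y(x)$ from $\pi_Y(y)$ if and only if it crosses $Y$ and separates $x$ from $y$. It separates $x$ from $\pi_Y(x)$ if and only if it separates $x$ from $Y$.
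\item If $Y'$ is also convex, then $\pi_Y(Y')$ is convex, and the projection onto it is $\pi_Y\circ\pi_{Y'}$. There is an element $w$ of length $d(Y,Y')$, the \emph{bridge}, with $\pi_{Y'}(a)=aw$ for all $a\in\pi_Y(Y')$. Every letter of $w$ is adjacent to the label of every hyperplane crossing $\pi_Y(Y')$.
\item The convex hull of the $R$-neighbourhood of $Y$ lies in the $R|\Gamma|$-neighbourhood of $Y$.
\end{enumerate}

\subsection{Convex-cocompact subgroups}

A subgroup $K\leq A$ is \emph{convex-cocompact} if it acts with finitely many orbits on some non-empty convex set, or equivalently on its convex hull $X_K$. In this case we write $\pi_K=\pi_{X_K}$. We choose orbit representatives in $X_K$, one of them being $1$, and let $r_K(y)\in K$ be the element taking a representative to $\pi_K(y)$. The map $r_K\colon A\to K$ is a $K$-equivariant retraction, and $r_K(y)\approx\pi_K(y)$.

The next three lemmas are variants of known facts; compare~\cite{Fio}.

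\begin{lem}
\label{lem: orbits}
Let $P,Q\leq A$ be convex-cocompact. There is $N$ such that for every $h\in A$ the group $P\cap hQh^{-1}$ acts on $\pi_P(hX_Q)$ with at most $N$ orbits. In particular these groups are convex-cocompact, and they fall into finitely many $P$-conjugacy classes.
\end{lem}
\begin{proof}
Let $w$ be the bridge from $X_P$ to $hX_Q$. To $a\in\pi_P(hX_Q)$ assign the $P$-orbit of $a$ in $X_P$ and the $hQh^{-1}$-orbit of $aw$ in $hX_Q$. There are boundedly many such pairs. If $a$ and $b$ are assigned the same pair, then $ba^{-1}=(bw)(aw)^{-1}$ lies in $P\cap hQh^{-1}$.

After translating by an element of $P$, the connected set $\pi_P(hX_Q)$ contains one of finitely many points. The group is generated by those of its elements which move this point by at most $2N+1$.
\end{proof}

\begin{lem}
\label{lem: transport}
Let $P,Q\leq A$ be convex-cocompact, and let $K\leq Q$. For all $y\in Q$ and all $h\in A$ with $Q\cap h^{-1}Ph=K$ we have
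\[ r_P(hy)\approx h\,r_K(y)\,h^{-1}\,r_P(h) \]
\end{lem}
\begin{proof}
Let $\pi$ be the projection onto $h^{-1}X_P$; it is $K$-equivariant. By Lemma~\ref{lem: orbits}, every point of $\pi(X_Q)$ is within distance $N$ of the $K$-invariant convex subset $\pi(X_K)$. The point of $\pi(X_K)$ nearest to $\pi(y)$ is $\pi(\pi_K(y))$. Therefore
\[ \pi(y)\approx\pi(\pi_K(y))\approx\pi(r_K(y))=r_K(y)\,\pi(1) \]
Now multiply by $h$ on the left.
\end{proof}

For $K$ convex-cocompact, $a\in X_K$ and $\Delta\subseteq\Gamma$, put $S_K(a,\Delta)=K\cap aA_\Delta a^{-1}$. This group commutes with $aA_{\lk(\Delta)}a^{-1}$.

\begin{lem}
\label{lem: factors}
Every point of $X_K\cap aA_\Delta$ is at bounded distance from the orbit $S_K(a,\Delta)\,a$.
\end{lem}
\begin{proof}
The set is convex, and two of its points in the same $K$-orbit differ by an element of $S_K(a,\Delta)$.
\end{proof}

\subsection{Centralisers and irreducible elements}

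An element of $A$ is \emph{irreducible} if it is conjugate to a cyclically reduced element whose support is non-empty and is not a join. Splitting the support into join factors expresses any non-trivial element as a product of commuting irreducible elements, its \emph{components}. Two elements are \emph{commensurable} if they have a common non-trivial power.

Servatius' Centraliser Theorem~\cite{Ser} says the following. An element commutes with $g$ if and only if it commutes with all components of $g$. If $g=ag_1a^{-1}$ is irreducible, with $g_1$ cyclically reduced of support $\Delta$, then
\begin{equation}
\label{eqn: servatius}
C_A(g)=\langle g_0\rangle\times aA_{\lk(\Delta)}a^{-1}
\end{equation}
where $g_0$ is the maximal root of $g$. In particular an element and its non-trivial powers have the same centraliser. Irreducible elements generate convex-cocompact subgroups~\cite[Section 3]{Fio}, and hence the groups in \eqref{eqn: servatius} are convex-cocompact.

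From now on $G\leq A$ is convex-cocompact. By a \emph{centraliser} we mean a subgroup $C_G(S)$ with $S\subseteq G$. Centralisers are closed under intersection and $G$-conjugation, and contain all roots in $G$ of their elements. As $G$ is linear, they satisfy the descending chain condition. So each is a finite intersection of $G$ with groups as in \eqref{eqn: servatius}, and is convex-cocompact by Lemma~\ref{lem: orbits}. Every abelian subgroup lies in an abelian centraliser, namely the centre of its own centraliser.

\begin{lem}
\label{lem: components}
If $K$ is convex-cocompact, then each component of an element of $K$ has a non-trivial power in $K$. Hence an abelian centraliser has a finite index subgroup generated by irreducible elements.
\end{lem}
\begin{proof}
Conjugating, we may assume that $g\in K$ is cyclically reduced. For a component $g_1$ and $m\geq0$ we have $g_1^m\in[1,g^m]\subseteq X_K$, and two of these points lie in the same $K$-orbit.
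\end{proof}

Let $g\in G$ be irreducible, and put $P_g=C_G(g)$. Let $t_g\colon P_g\to\R$ be the homomorphism which vanishes on the second factor of \eqref{eqn: servatius} and sends $g$ to $1$. If $t_g(s)\neq0$, then $s$ has a component commensurable with $g$. Thus
\begin{equation}
\label{eqn: star}
t_g(s)\neq0\ \Longrightarrow\ C_G(s)\leq P_g \tag{$\ast$}
\end{equation}
We extend $t_g$ to the Lipschitz function $\tau_g=t_g\circ r_{P_g}\colon A\to\R$, which satisfies $\tau_g(sy)=t_g(s)+\tau_g(y)$ for $s\in P_g$.

Let $\HH(g)$ be the set of hyperplanes crossed by a $g$-invariant bi-infinite geodesic, for instance the one through the points $ag_1^k$. It does not depend on the geodesic, and so it depends only on the commensurability class of $g$. Let $d_g(x,y)$ be the number of hyperplanes in $\HH(g)$ separating $x$ from $y$. Note that $d_{hgh^{-1}}(hx,hy)=d_g(x,y)$.

\begin{lem}
\label{lem: lines}
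Let $g\in G$ be irreducible and let $Q\leq G$ be convex-cocompact. There is $c$ such that the following hold.
\begin{enumerate}
\item All but at most $c$ of the hyperplanes separating $1$ from $g^k$ lie in $\HH(g)$.
\item For each $\lambda\in\R$ there is a hyperplane with $\tau_g\geq\lambda-c$ on one side and $\tau_g\leq\lambda+c$ on the other.
\item $|\tau_g(x)-\tau_g(y)|-c\leq d_g(x,y)\leq c\,|\tau_g(x)-\tau_g(y)|+c$.
\item If $hQh^{-1}\cap\langle g\rangle$ is trivial, then $d_g\leq c$ on $hX_Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is clear. Take a hyperplane in $\HH(g)$, and let $\hs$ be the side containing the positive end of the invariant geodesic. By \eqref{eqn: servatius}, $\ker t_g$ preserves $\hs$. For fixed $y$ we have $g^ky\in\hs$ when $k\gg0$, and $g^ky\notin\hs$ when $k\ll0$. Now $X_{P_g}$ is a finite union of orbits of $\ker t_g\times\langle g\rangle$. So within $X_{P_g}$ the function $\tau_g$ is bounded below on $\hs$ and above off $\hs$. As the hyperplane crosses $X_{P_g}$, the same is true in $A$. Since $\HH(g)$ is a non-empty finite union of free $\langle g\rangle$-orbits, (2) and (3) follow.

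The hyperplanes in $\HH(g)$ cross $X_{\langle g\rangle}$, so (4) follows from Lemma~\ref{lem: orbits} with $P=\langle g\rangle$.
\end{proof}

\begin{lem}
\label{lem: far}
Let $P$ be a centraliser, and let $t\colon P\to\R$ be a homomorphism such that $C_G(s)\leq P$ whenever $t(s)\neq0$. There is $C$ such that $t\circ r_P$ varies by at most $C$ on each convex set $Y\subseteq X_G$ with $d(Y,X_P)>C$.
\end{lem}
\begin{proof}
Let $w$ be the bridge from $X_P$ to $Y$, let $\Delta$ be its support, and take $a\in\pi_P(Y)$. Then $\pi_P(Y)\subseteq X_P\cap aA_{\lk(\Delta)}$. Translating by $P$, we may assume that $a$ is one of finitely many points.

If $t$ vanishes on $S_P(a,\lk(\Delta))$, then $t\circ r_P$ is bounded on $Y$ by Lemma~\ref{lem: factors}. Otherwise $S_G(a,\Delta)$ commutes with an element on which $t$ is non-zero, and so it lies in $P$. By Lemma~\ref{lem: factors} the point $aw\in Y$ is then at bounded distance from $Pa\subseteq X_P$, which is excluded for large $C$.
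\end{proof}

\begin{lem}
\label{lem: commute}
Let $g_1,g_2\in G$ be irreducible elements which do not commute. Then $\min_i d_{g_i}(1,y)$ is bounded for $y\in X_G$.
\end{lem}
\begin{proof}
Write $P_i=P_{g_i}$. Since $P_1\cap\langle g_2\rangle$ is trivial, $\tau_{g_2}$ is bounded on $X_{P_1}$ by Lemma~\ref{lem: lines}. Likewise $\tau_{g_1}$ is bounded on $X_{P_2}$. Put $b=\pi_{P_2}(y)$ and $Y=[b,y]$, so that $\tau_{g_2}$ is constant on $Y$. If $|\tau_{g_2}(y)|$ is large, then $Y$ is far from $X_{P_1}$. Lemma~\ref{lem: far} and \eqref{eqn: star} then give $\tau_{g_1}(y)\approx\tau_{g_1}(b)\approx0$.
\end{proof}

\section{Coning off centralisers}
\label{sec: coning}

A \emph{structure} on $G$ is an embedding of $G$ as a convex-cocompact subgroup of a RAAG. From now on we fix two structures, $G\leq A$ and $G\leq A'$, and use primes for objects associated to the second. Centralisers are convex-cocompact in both. For elements of $G$, the relation $\approx$ does not depend on the structure.

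In this section $Q$ is a non-abelian centraliser, with centre $Z(Q)$. The construction below is modelled on those of Genevois~\cite{Gen} and Abbott--Behrstock--Durham~\cite{ABD}.

\begin{dfn}
A \emph{peripheral family} for $Q$ is a finite set $\PP$ of centralisers properly contained in $Q$, with the following members among others:
\begin{enumerate}[i)]
\item the centre $Z(Q)$;
\item the group $C_Q(S)$, whenever $S=S_Q(a,\Delta)$ is not central in $Q$ and $a$ is one of the chosen orbit representatives in $X_Q$;
\item the groups defined as in ii) using the second structure.
\end{enumerate}
\end{dfn}

Fix such a family. Let $\hd$ be the word metric on $Q$ with respect to the union of a finite generating set and the members of $\PP$. We pull $\hd$ back to $X_Q$ along $r_Q$, and to $X'_Q$ along $r'_Q$. Adjacent vertices are at bounded $\hd$-distance, and the hull of each member of $\PP$ is $\hd$-bounded. All results of this section hold for both structures, with the same $\hd$.

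A \emph{rectangle} is a triple $(a;b,c)$ of points such that every letter of $a^{-1}b$ is adjacent to every letter of $a^{-1}c$. If $b,c\in[x,y]$, then $(\mu(x,b,c);b,c)$ is a rectangle. Indeed, a hyperplane separating $\mu(x,b,c)$ from $b$ and one separating it from $c$ must cross, since $x$, $b$, $c$ and $y$ lie in the four quadrants.

\begin{lem}
\label{lem: rectangles}
There is $N$ such that each rectangle $(a;b,c)$ in $X_Q$ satisfies either $\hd(a,c)\leq N$, or both $d(Z(Q)a,b)\leq N$ and $\hd(a,b)\leq N$.
\end{lem}
\begin{proof}
We may assume that $a$ is an orbit representative. Let $\Delta$ be the support of $a^{-1}b$, and let $S=S_Q(a,\Delta)$. By Lemma~\ref{lem: factors}, the point $b$ is at bounded distance from $Sa$, and $c$ is at bounded distance from $C_Q(S)a$. Either $S\leq Z(Q)$ or $C_Q(S)\in\PP$.
\end{proof}

\begin{prop}
\label{prop: hyperbolic}
The Cayley graph of $(Q,\hd)$ is hyperbolic. For $x,y\in X_Q$, the set $r_Q([x,y])$ is at bounded Hausdorff distance from any geodesic of this graph joining $r_Q(x)$ to $r_Q(y)$.
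\end{prop}
\begin{proof}
We use the criterion of Masur--Schleimer and Bowditch~\cite[Proposition 3.1]{Bow}. Suppose that each pair $x,y$ of vertices of a connected graph is assigned a connected subgraph $L(x,y)$ containing them. Suppose that $L(x,y)$ has bounded diameter when $x$ and $y$ are equal or adjacent, and always lies in a bounded neighbourhood of $L(x,z)\cup L(z,y)$. Then the graph is hyperbolic, and $L(x,y)$ is at bounded Hausdorff distance from any geodesic between $x$ and $y$.

For $x,y\in Q$ let $L(x,y)$ be $r_Q([x,y])$, with the images of adjacent vertices joined by geodesics. The first condition holds since hulls of members of $\PP$ are $\hd$-bounded. Some geodesic $\alpha$ of $A$ from $x$ to $y$ passes through $\mu(x,y,z)$, and it lies in $[x,z]\cup[z,y]$. So for the second condition it suffices to show that each $b\in[x,y]$ is $\hd$-close to $\alpha$.

As $c$ runs along $\alpha$, the point $a=\mu(x,b,c)$ moves from $x$ to $b$ in steps of length at most $1$. If $\hd(x,b)\leq N$ we are done. Otherwise take the last $c$ with $\hd(a,b)>N$. Then $\hd(a,b)$ is bounded, and $\hd(a,c)\leq N$ by Lemma~\ref{lem: rectangles}.

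Finally, moving $x$ and $y$ a bounded distance in $A$ moves $[x,y]$ a bounded distance, so the statement extends from $Q$ to $X_Q$.
\end{proof}

It follows that $\mu(x,y,z)$ is $\hd$-close to all three sides of the geodesic triangle on $r_Q(x),r_Q(y),r_Q(z)$. In particular, \emph{if a triple in $X_Q$ is $\hd$-close to a triple in $X'_Q$, then their medians are $\hd$-close}.

\begin{lem}
\label{lem: bgi}
Let $P\in\PP$. There are $C$ and a finite set $E\subseteq P$ such that if $x,y\in Q$ and $\hd(1,[x,y])>C$, then $r_P(x)^{-1}r_P(y)\in(Z(Q)\cap P)E$.
\end{lem}
\begin{proof}
Let $a=\pi_P(x)$ and $b=\pi_P(y)$, and let $w$ be the bridge from $X_P$ to $[x,y]$. Then $(a;b,aw)$ is a rectangle, and $aw\in[x,y]$. As $\hd(1,a)$ is bounded, for large $C$ we have $\hd(a,aw)>N$, and hence $d(Z(Q)a,b)\leq N$. So $r_P(x)^{-1}r_P(y)$ lies in one of finitely many cosets of $Z(Q)$. Each of them meets $P$ in the empty set or in a coset of $Z(Q)\cap P$.
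\end{proof}

\begin{lem}
\label{lem: halfspace}
There is $C$ such that for distinct $x,y\in X_Q$ there is a halfspace $\hs$ containing $x$ but not $y$, with $\hd(x,\mu(x,y,z))\leq C$ for all $z\in\hs\cap X_Q$.
\end{lem}
\begin{proof}
Let $\hs_1,\dots,\hs_k$ be the halfspaces which contain $x$ but not $y$, and whose hyperplanes are dual to edges at $x$. These hyperplanes pairwise cross, so $k\leq|\Gamma|$. The only point of $[x,y]$ in all the $\hs_i$ is $x$.

If the lemma fails for $C=N|\Gamma|$, then there are points $b_i\in\hs_i\cap[x,y]$ with $\hd(x,b_i)>C$. Put $c_1=b_1$ and $c_{i+1}=\mu(x,c_i,b_{i+1})$. By Lemma~\ref{lem: rectangles}, $c_{i+1}$ is within $\hd$-distance $N$ of $c_i$ or of $b_{i+1}$. Hence $\hd(x,c_k)>0$. But $c_k$ lies in $[x,y]$ and in every $\hs_i$, a contradiction.
\end{proof}

\section{Comparing projections}
\label{sec: projections}

Given a centraliser $P$, we measure the difference between the two projections onto it by
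\[ D_P(y)=r_P(y)^{-1}\,r'_P(y)\in P \qquad (y\in G) \]

\begin{dfn}
Let $P\leq Q$ be centralisers. A subgroup $Z\leq P$ is \emph{$(P,Q)$-admissible} if it is abelian and $C_Q(Z)\not\leq P$. A subset of $P$ is \emph{$(P,Q)$-small} if it is contained in a finite product of finite subsets of $P$ and $(P,Q)$-admissible subgroups.
\end{dfn}

Small sets are closed under finite unions, finite products, and inversion.

\begin{prop}
\label{prop: projections}
For all centralisers $P\leq Q$, the set $D_P(Q)$ is $(P,Q)$-small.
\end{prop}
\begin{proof}
We induct on $Q$, using the descending chain condition. If $P=Q$, then $D_P$ is trivial on $Q$. If $P\neq Q$ and $Q$ is abelian, then $P$ is itself admissible. In the remaining case choose a peripheral family $\PP$ for $Q$ containing $P$.

\begin{claim}
\label{claim: step}
For each $Q_1\in\PP$ there is a $(P,Q)$-small set $B$ such that $D_P(hy)\in B\,D_P(h)\,B$ for all $h\in Q$ and $y\in Q_1$.
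\end{claim}
\begin{proof}
It suffices to compare every element of the coset $hQ_1$ with one preferred representative. By Lemma~\ref{lem: orbits} we may therefore assume that the centraliser $K=Q_1\cap h^{-1}Ph$ belongs to a fixed finite list.

Put $m=r_P(h)^{-1}h\in Q$, and define a homomorphism $\theta\colon K\to P$ by $\theta(k)=mkm^{-1}$. Lemma~\ref{lem: transport}, applied in both structures, gives
\[ D_P(hy)=e\cdot r_P(h)^{-1}\,h\,D_K(y)\,h^{-1}\,r'_P(h)\cdot e'=e\,\theta(D_K(y))\,D_P(h)\,e' \]
with $e$ and $e'$ in a fixed finite subset of $P$.

By equivariance $\theta(k)=r_P(h)^{-1}r_P(hk)$, and the length of this element is bounded in terms of that of $k$. As $K$ is finitely generated, only finitely many homomorphisms $\theta$ occur.

By induction $D_K(Q_1)$ is $(K,Q_1)$-small. It remains to see that $\theta$ takes a $(K,Q_1)$-admissible subgroup $Z$ to a $(P,Q)$-admissible one. Take $s\in C_{Q_1}(Z)$ outside $K$. Then $msm^{-1}\in Q$ centralises $\theta(Z)$. It does not lie in $P$, since $s\notin h^{-1}Ph=m^{-1}Pm$.
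\end{proof}

The conclusion of the claim also holds, with $B$ finite, when $y$ ranges over a finite generating set of $Q$. Hence $D_P$ takes each $\hd$-ball about $1$ to a small set.

Fix a large $R$, and take $y\in Q$ with $\hd(1,y)>R$. Let $x$ be the point at distance $R$ from $1$ on a $\hd$-geodesic from $1$ to $y$. By Proposition~\ref{prop: hyperbolic}, both intervals $[x,y]$ and $[x,y]'$ are $\hd$-far from $1$. So Lemma~\ref{lem: bgi} applies in both structures, and shows that
\[ D_P(y)\in E^{-1}\,Z\,D_P(x)\,Z\,E' \]
where $E,E'\subseteq P$ are finite and $Z=Z(Q)\cap P$. The group $Z$ is admissible because $P\neq Q$, and $D_P(x)$ lies in a small set.
\end{proof}

We will use the proposition through two of its consequences.

\begin{cor}
\label{cor: coned}
Every non-abelian centraliser $Q$ has a peripheral family for which $\hd(r_Q(y),r'_Q(y))$ is bounded for $y\in G$.
\end{cor}
\begin{proof}
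The set $D_Q(G)$ lies in a finite product of finite sets and abelian subgroups $Z\leq Q$. For each such $Z$ which is not central, add $C_Q(Z)$ to the family.
\end{proof}

\begin{cor}
\label{cor: tau}
Let $g\in G$ be irreducible in $A'$, and let $P=P_g$. Then $t'_g(r_P(y))\approx\tau'_g(y)$ for $y\in G$.
\end{cor}
\begin{proof}
By \eqref{eqn: star}, $t'_g$ vanishes on $(P,G)$-admissible subgroups. So it is bounded on $D_P(G)$.
\end{proof}

\section{Compatible points}
\label{sec: compatible}

For $x\in X_G$ and $x'\in X'_G$ we write $\dot x=r_G(x)$ and $\dot x'=r'_G(x')$. Fix a $G$-invariant set $\Omega\subseteq X_G\times X'_G$ consisting of finitely many orbits. For $(y,y')\in\Omega$ we have $y\approx\dot y$ in $A$ and $y'\approx\dot y$ in $A'$.

\begin{dfn}
A pair $(x,x')\in X_G\times X'_G$ is \emph{compatible} if for all halfspaces $\hs\ni x$ of $A$ and $\hs'\ni x'$ of $A'$ the set $\hs\times\hs'$ contains a point of $\Omega$. We call such a point a \emph{witness}.
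\end{dfn}

The set of compatible pairs is $G$-invariant. Throughout this section $(x,x')$ ranges over it.

\begin{lem}
\label{lem: compatible coned}
Let $Q$ be a non-abelian centraliser, with a peripheral family as in Corollary~\ref{cor: coned}. Then $\hd(r_Q(x),r'_Q(x'))$ is bounded.
\end{lem}
\begin{proof}
Let $a=\pi_Q(x)$ and $a'=\pi'_Q(x')$, and let $p=r_Q(x)$ and $p'=r'_Q(x')$. We may assume that $p\neq p'$, so that $a\neq p'$ and $a'\neq p$. Lemma~\ref{lem: halfspace}, applied to $(a,p')$ in $A$ and to $(a',p)$ in $A'$, gives halfspaces $\hs\ni a$ and $\hs'\ni a'$. Their hyperplanes cross $X_Q$ and $X'_Q$ respectively, and so $x\in\hs$ and $x'\in\hs'$.

Let $(y,y')$ be a witness. Then $\pi_Q(y)\in\hs$ and $\pi'_Q(y')\in\hs'$. Hence $\mu(a,p',\pi_Q(y))$ is $\hd$-close to $p$, and $\mu'(p,a',\pi'_Q(y'))$ is $\hd$-close to $p'$. By Corollary~\ref{cor: coned}, both triples are $\hd$-close to $(p,p',r_Q(\dot y))$. So the two medians are $\hd$-close.
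\end{proof}

\begin{prop}
\label{prop: lines}
There are a finite set $\LL\subseteq G$ of elements irreducible in $A'$, and a constant $C$, with the following property. All but at most $C$ of the hyperplanes of $A'$ separating $\dot x$ from $x'$ lie in $\HH'(g_1)\cup\dots\cup\HH'(g_k)$, for some $k\leq C$ and some $G$-conjugates $g_i$ of elements of $\LL$.
\end{prop}
\begin{proof}
For a centraliser $Q$, let $\mathcal S_Q(x,x')$ be the set of hyperplanes of $A'$ which cross $X'_Q$ and separate $\dot x$ from $x'$. These are the hyperplanes separating $\pi'_Q(\dot x)$ from $\pi'_Q(x')$. We prove the statement for $\mathcal S_Q(x,x')$ by induction on $Q$, with $\LL$ and $C$ depending on $Q$. The case $Q=G$ is the proposition.

Suppose that $Q$ is abelian. By Lemma~\ref{lem: components}, it has a finite index subgroup generated by elements $g_1,\dots,g_k$ which are irreducible in $A'$. Any two points of $X'_Q$ are joined by a chain made of two steps of bounded length and $k$ steps from some $q\in Q$ to $qg_i^m$. Now apply Lemma~\ref{lem: lines}(1), noting that $q\HH'(g_i)=\HH'(g_i)$.

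Suppose that $Q$ is not abelian, and let $\PP$ be as in Corollary~\ref{cor: coned}. That corollary and Lemma~\ref{lem: compatible coned} bound $\hd(r'_Q(\dot x),r'_Q(x'))$. So $\pi'_Q(\dot x)$ and $\pi'_Q(x')$ are joined by a chain of boundedly many steps, each of which has bounded length or stays in a set $hX'_{Q_1}$ with $h\in Q$ and $Q_1\in\PP$. Every hyperplane in $\mathcal S_Q(x,x')$ separates the ends of some step. If it crosses $hX'_{Q_1}$, then it belongs to $h\,\mathcal S_{Q_1}(h^{-1}x,h^{-1}x')$, to which the inductive hypothesis applies.
\end{proof}

So far $\dot x$ and $\dot x'$ could differ by a product of large powers of non-commuting elements. The next lemma will rule this out.

\begin{lem}
\label{lem: near}
Let $g\in G$ be irreducible in $A'$, and let $P=P_g$. There is $C$ such that $d'_g(\dot x,x')>C$ implies $d(x,X_P)\leq C$.
\end{lem}
\begin{proof}
Suppose that $d(x,X_P)$ is large. At least $d(x,X_P)/|\Gamma|$ of the hyperplanes separating $x$ from $X_P$ share a label, and these are nested. The one closest to $x$ bounds a halfspace $\hs\ni x$ which is far from $X_P$. By \eqref{eqn: star} and Lemma~\ref{lem: far}, the function $t'_g\circ r_P$ varies by a bounded amount on $\hs\cap X_G$. Hence for all $(y,y')\in\Omega$ with $y\in\hs$ Corollary~\ref{cor: tau} gives
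\[ \tau'_g(y')\approx\tau'_g(\dot y)\approx t'_g(r_P(y))\approx t'_g(r_P(x))\approx\tau'_g(\dot x) \]
If $d'_g(\dot x,x')$ is large, then so is $|\tau'_g(\dot x)-\tau'_g(x')|$. Applying Lemma~\ref{lem: lines}(2) with $\lambda$ half-way between these two values, we find a halfspace $\hs'\ni x'$ containing no such $y'$. Then $\hs\times\hs'$ has no witness, a contradiction.
\end{proof}

\begin{prop}
\label{prop: pairs}
There are a finite family $\ZZ$ of abelian centralisers and a finite set $E\subseteq G$ such that $\dot x'\in\dot xZE$ for some $Z\in\ZZ$.
\end{prop}
\begin{proof}
Translating, we may assume that $\dot x=1$. Consider one of the conjugates $hgh^{-1}$, with $g\in\LL$, given by Proposition~\ref{prop: lines}. Apply Lemma~\ref{lem: near} to $g$ and the pair $(h^{-1}x,h^{-1}x')$. Either $d'_{hgh^{-1}}(1,x')$ is bounded, or $h^{-1}$ is at bounded distance from $P_g$. In the latter case $hgh^{-1}$ is one of finitely many elements.

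There is thus a finite set $\LL^+$ of elements irreducible in $A'$, independent of $(x,x')$, such that all but boundedly many hyperplanes separating $1$ from $x'$ lie in $\bigcup_{g\in\LL^+}\HH'(g)$. We may assume that no two elements of $\LL^+$ are commensurable.

Let $g_1,\dots,g_k$ be the elements $g\in\LL^+$ for which $d'_g(1,x')$ exceeds the bounds that Lemma~\ref{lem: commute} gives for the non-commuting pairs in $\LL^+$. They commute with each other, and $t'_{g_i}(g_j)=0$ for $i\neq j$. Put
\[ z=g_1^{m_1}\cdots g_k^{m_k},\qquad m_i=\lfloor\tau'_{g_i}(x')\rfloor \]
As $\tau'_{g_i}(z)=m_i$, boundedly many hyperplanes of each $\HH'(g_i)$ separate $z$ from $x'$. Any other hyperplane separating $z$ from $x'$ separates $1$ from $x'$ or $1$ from $z$. There are boundedly many of the first kind by the above, and of the second kind by Lemma~\ref{lem: lines}(1).

So $\dot x'\approx z$. Finitely many groups $\langle g_1,\dots,g_k\rangle$ occur, and each lies in an abelian centraliser.
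\end{proof}

\begin{cor}
\label{cor: medians}
Let $m,m'\colon G^3\to G$ be the coarse medians $r_G\circ\mu$ and $r'_G\circ\mu'$. Then $m(x,y,z)^{-1}m'(x,y,z)$ always lies in a fixed finite union of cosets of abelian subgroups.
\end{cor}
\begin{proof}
A halfspace containing the median of three points contains two of them. So $(\mu(x,y,z),\mu'(x,y,z))$ is compatible, with $\Omega$ the diagonal copy of $G$.
\end{proof}

We need a version of Proposition~\ref{prop: pairs} for several structures at once.

\begin{thm}
\label{thm: flat}
Suppose that $G$ has $n$ structures, with hulls $X^1,\dots,X^n$, and that $\Omega\subseteq\prod_iX^i$ is a finite union of $G$-orbits. There are a finite family $\ZZ$ of abelian centralisers and a finite set $E\subseteq G$ with the following property. Let $(x_i)\in\prod_iX^i$ be such that each pair $(x_i,x_j)$, $i\neq j$, is compatible for the projection of $\Omega$. Then $\dot x_1,\dots,\dot x_n\in\dot x_1ZE$ for some $Z\in\ZZ$.
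\end{thm}
\begin{proof}
We may assume that $n\geq2$ and $\dot x_1=1$. We work in the first structure. Let $\ZZ_0$ be the union of the families given by Proposition~\ref{prop: pairs} for all pairs of structures. By Lemma~\ref{lem: components} there is a finite set $\LL$ of pairwise incommensurable irreducible elements such that $\LL\cap Z$ generates a finite index subgroup of $Z$, for each $Z\in\ZZ_0$. Thus $\dot x_i\approx z_i$, where $z_i$ is a product of powers of the elements of $\LL\cap Z_i$, for some $Z_i\in\ZZ_0$.

Fix a large $R$. Call $g\in\LL$ \emph{big} for $i$ if its exponent $t_g(z_i)$ in $z_i$ has absolute value greater than $R$. We claim that any two big elements commute.

Suppose that $g$ is big for $i$, that $g^*$ is big for $j$, and that they do not commute. As $Z_j$ is abelian and contains $g^*$, it meets $\langle g\rangle$ trivially. By Lemma~\ref{lem: lines}, $d_g(1,z_j)$ is bounded while $d_g(1,z_i)$ is large. So $d_g(\dot x_i,\dot x_j)$ is large, and by symmetry so is $d_{g^*}(\dot x_i,\dot x_j)$. On the other hand, $\dot x_i$ and $\dot x_j$ are at bounded distance from $\dot x_iZ$ for some $Z\in\ZZ_0$. By Lemma~\ref{lem: lines}(4), the abelian group $\dot x_iZ\dot x_i^{-1}$ contains non-trivial powers of both $g$ and $g^*$. Then $g$ and $g^*$ commute, a contradiction.

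Deleting from $z_i$ the factors which are not big for $i$ moves it a bounded distance. So all the $\dot x_i$ are at bounded distance from the abelian group generated by the big elements. There are finitely many such groups.
\end{proof}

In the absence of twists the abelian error disappears. The following is closely related to results of~\cite{Fio,FLS}.

\begin{prop}
\label{prop: untwisted}
If the two structures have the same irreducible elements in $G$, then $\dot x\approx\dot x'$ for compatible pairs $(x,x')$.
\end{prop}
\begin{proof}
Let $g\in G$ be irreducible. By Lemma~\ref{lem: components}, each element of $P_g$ has a power which is a product of irreducible elements of $P_g$. On such a factor $t_g$ and $t'_g$ both vanish, unless it is commensurable with $g$, in which case they agree. So $t_g=t'_g$, and Corollary~\ref{cor: tau} gives $\tau_g(y)\approx\tau'_g(y')$ for $(y,y')\in\Omega$.

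If $\tau_g(x)$ and $\tau'_g(x')$ were far apart, Lemma~\ref{lem: lines}(2) would give a pair of halfspaces with no witness. Hence $\tau'_g(x')\approx\tau_g(x)\approx\tau'_g(\dot x)$, and $d'_g(\dot x,x')$ is bounded. By $G$-invariance the same bound holds for all conjugates of $g$. Proposition~\ref{prop: lines} finishes the proof.
\end{proof}

\section{Proof of the main theorem: preliminaries}
\label{sec: main}

From now on $\oG$ contains the convex-cocompact subgroup $G\leq A$ as a normal subgroup of finite index $n$. We write $d$ also for a word metric on $\oG$.

\begin{dfn}
\label{dfn: untwisted}
We say that $\oG$, or the outer action it induces, is \emph{untwisted} if conjugation by $\oG$ preserves the set of irreducible elements of $G$.
\end{dfn}

Untwisted automorphisms of RAAGs, and more generally automorphisms preserving the coarse median, do preserve this set~\cite{Fio}.

A \emph{classifying space for proper actions} of $\oG$ is a $\oG$-CW complex with finite stabilisers in which every finite subgroup has a contractible fixed set.

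\begin{thm}
\label{thm: main}
\leavevmode
\begin{enumerate}
\item The group $\oG$ has a cocompact classifying space for proper actions.
\item It acts properly on a locally finite, finite-dimensional CAT(0) cube complex $W$ which coarsely retracts onto $\oG$. If $\oG$ is untwisted, the action on $W$ is cocompact.
\end{enumerate}
\end{thm}

Since $G$ is torsion-free, it acts freely on both spaces, and the quotients by $G$ give the theorem of the introduction. Let us deduce the corollary before turning to the proof.

\begin{proof}[Proof of the corollary]
Finite index subgroups of special groups are special, so we may assume that the special subgroup is normal. Part (1) follows from Theorem~\ref{thm: main}(1).

Fix a vertex $o\in W$ and a coarse retraction $\rho$. For $x,y\in\oG$ let $c_{x,y}\colon[0,1]\to W$ be the CAT(0) geodesic from $xo$ to $yo$. Put $\sigma(x,y,0)=x$ and $\sigma(x,y,1)=y$, and $\sigma(x,y,t)=x\rho(c_{1,x^{-1}y}(t))$ for $0<t<1$. The map $\sigma$ is equivariant, and $\sigma(x,y,t)\approx\rho(c_{x,y}(t))$. Convexity of the metric of $W$ gives
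\[ d\big(\sigma(x,y,t),\sigma(x',y',t')\big)\leq C\big(d(x,x')+d(y,y')+|t-t'|\,d(x,y)+1\big) \]
Interpolating, we obtain the paths required in (2).

Parts (3) and (4) now follow by a standard argument (compare~\cite{AB}). Let $a=(a_j)$ and $b=(b_j)$ be finite lists of elements of length at most $\ell$, with $\gamma^{-1}a\gamma=b$. We have $a_j\sigma(1,\gamma,t)=\sigma(a_j,\gamma b_j,t)$. So there is an edge path from $1$ to $\gamma$, of length linear in $d(1,\gamma)$, along which all entries of the lists $p^{-1}ap$ have length at most $C'(\ell+1)$.

If two of these lists coincide, we can excise the subpath between them and obtain another conjugator. Hence there is a conjugator of length at most the number of such lists. As the word problem is solvable, this proves (3). If $a=b$, then two points with the same list differ by left multiplication by an element centralising $a$. So the path stays at bounded distance from the centraliser, which proves (4).

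Lastly, let $H\leq\Aut(G)$ be finite and take $\oG=G\rtimes H$. The fixed subgroup of $H$ in $G$ has finite index in the centraliser and in the normaliser of $H$ in $\oG$. So it is undistorted, and it acts freely and cocompactly on the contractible fixed set of $H$ in the space of Theorem~\ref{thm: main}(1).
\end{proof}

\subsection{Constructing the cube complex}

Write $X=X_G$, and choose representatives $s_1,\dots,s_n$ for the cosets of $G$. The group $\oG$ acts on the set of maps $w\colon\oG\to X$ satisfying $w(gs)=g\,w(s)$ for $g\in G$, by $(\gamma w)(s)=w(s\gamma)$. The coordinates $w_i=w(s_i)$ identify this set with $X^n$, and the action is by automorphisms of the product cube complex. The subgroup $G$ acts on the $i$th factor through $\iota_i(g)=s_igs_i^{-1}$. Thus we have $n$ structures $\iota_i$ on $G$.

Let $o=(1,\dots,1)$ and $\Omega=\oG o$, and let $M\subseteq X^n$ be the median subalgebra generated by $\Omega$. Being a median algebra with finite intervals, $M$ is the vertex set of a CAT(0) cube complex $W$, in which two vertices are adjacent if and only if exactly one wall of $M$ separates them~\cite{Che,Rol}. The dimension of $W$ is at most that of $X^n$, and $\oG$ acts on $W$ with finite stabilisers.

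\begin{lem}
\label{lem: adjacent}
Adjacent vertices of $W$ are at bounded distance in $X^n$. In particular $W$ is locally finite.
\end{lem}
\begin{proof}
The hyperplanes of $X^n$ separating two adjacent vertices all induce the same partition of $M$. Halfspaces are subalgebras, so this partition is non-trivial on $\Omega$. Hence there are $\gamma\in\oG$ and a generator $s$ such that all these hyperplanes separate $\gamma o$ from $\gamma so$.
\end{proof}

The \emph{shadows} of $w\in M$ are the $n$ elements $s_i^{-1}r_G(w_i)$ of $\oG$. The element $s^{-1}r_G(w(s))$ depends only on the coset $Gs$. It follows that the shadows of $\gamma w$ are, up to order, the $\gamma$-translates of the shadows of $w$. By Lemma~\ref{lem: adjacent}, corresponding shadows of adjacent vertices are at bounded distance.

\begin{prop}
\label{prop: shadows}
There is a finite family $\ZZ$ of abelian centralisers in $G$ such that the shadows of any $w\in M$ are at bounded distance from a single coset $\gamma Z$ with $Z\in\ZZ$. If $\oG$ is untwisted, they are at bounded distance from each other.
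\end{prop}
\begin{proof}
Take $i\neq j$ and halfspaces $\hs\ni w_i$ and $\hs'\ni w_j$. The set
\[ \{v\in X^n\mid v_i\notin\hs\text{ or }v_j\notin\hs'\} \]
is a median subalgebra, since among any three of its points two satisfy the same condition. It does not contain $w$, so it does not contain $\Omega$. Thus $(w_i,w_j)$ is compatible.

In the structure $\iota_i$ we have $\dot w_i=s_i^{-1}r_G(w_i)s_i$, which is at bounded distance from the $i$th shadow. Now apply Theorem~\ref{thm: flat} and Proposition~\ref{prop: untwisted}.
\end{proof}

In the untwisted case, translating one shadow to $1$ moves $w$ into a fixed finite set. So the action on $W$ is cocompact.

\section{Proof of the main theorem: part I}
\label{sec: part I}

In this section we construct the coarse retraction, by averaging the shadows. Let $\ZZ$ be as in Proposition~\ref{prop: shadows}. Its members are finitely generated free abelian groups.

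\begin{dfn}
An element $m\in\oG$ is an \emph{$R$-mean} of $y_1,\dots,y_n\in\oG$ if there are $Z\in\ZZ$ and $z_1,\dots,z_n\in Z$ such that $z_1\cdots z_n=1$ and $d(y_i,mz_i)\leq R$ for all $i$.
\end{dfn}

This notion is invariant under left translation and under reordering the $y_i$.

\begin{lem}
\label{lem: means}
For each $R$, any two $R$-means of the same tuple are at bounded distance.
\end{lem}
\begin{proof}
Let $m$ and $\widetilde m$ be $R$-means, with data $(Z,z_i)$ and $(\widetilde Z,\widetilde z_i)$. Then $mz_i=\widetilde m\widetilde z_ie_i$, with $e_i$ of length at most $2R$. There are finitely many possibilities for $(Z,\widetilde Z,e_1,\dots,e_n)$, and we fix one. Put
\[ Z^*=e_1^{-1}\widetilde Ze_1,\qquad z_i^*=e_1^{-1}\widetilde z_ie_1,\qquad K=Z\cap Z^* \]
The elements $u_i=z_1^{-1}z_i\in Z$ and $u_i^*=(z_1^*)^{-1}z_i^*\in Z^*$ satisfy $u_i=u_i^*\,e_1^{-1}e_i$. Fix one solution $(v_i,v_i^*)\in Z\times Z^*$ of this equation. Then $u_i=k_iv_i$ and $u_i^*=k_iv_i^*$ for some $k_i\in K$.

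Write $k_1\cdots k_n=\kappa^nk_0$, where $\kappa\in K$ and $k_0$ lies in a fixed finite subset of $K$. The product of the $u_i$ is $z_1^{-n}$, and that of the $u_i^*$ is $(z_1^*)^{-n}$. Hence
\[ (z_1\kappa)^{-n}=k_0v_1\cdots v_n\quad\text{and}\quad(z_1^*\kappa)^{-n}=k_0v_1^*\cdots v_n^* \]
So $z_1\kappa$ and $z_1^*\kappa$ take finitely many values, and therefore so does
\[ m^{-1}\widetilde m=z_1(z_1^*)^{-1}e_1^{-1}=(z_1\kappa)(z_1^*\kappa)^{-1}e_1^{-1} \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}(2)]
By Proposition~\ref{prop: shadows}, the shadows of $w\in M$ are at bounded distance from points $\gamma u_1,\dots,\gamma u_n$, with all $u_i$ in some $Z\in\ZZ$. Write $u_1\cdots u_n=v^nu_0$, where $v\in Z$ and $u_0$ lies in a fixed finite subset of $Z$. Put $z_i=v^{-1}u_i$ for $i<n$, and $z_n=v^{-1}u_nu_0^{-1}$. This shows that $\gamma v$ is an $R$-mean of the shadows, with $R$ independent of $w$. Let $\rho(w)$ be any such $R$-mean.

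Both $\rho(\gamma w)$ and $\gamma\rho(w)$ are $R$-means of the shadows of $\gamma w$. If $w$ and $w'$ are adjacent, then both $\rho(w)$ and $\rho(w')$ are $R'$-means of the shadows of $w$, for a uniform $R'$. By Lemma~\ref{lem: means}, the map $\rho$ is coarsely equivariant and coarsely Lipschitz on the $1$-skeleton. Since $W$ is finite-dimensional, the $1$-skeleton is quasi-isometric to $W$, and we extend $\rho$ using nearest vertices.
\end{proof}

\section{Proof of the main theorem: part II}
\label{sec: part II}

It remains to build a cocompact classifying space for proper actions.

\subsection{Constructing a cover}

By Proposition~\ref{prop: shadows} and Lemma~\ref{lem: adjacent} there is $R$ with the following property: for each cube of $W$, all shadows of all its vertices lie within distance $R$ of a single coset $\gamma Z$, with $Z\in\ZZ$. We also take $R$ larger than the lengths of the $s_i$.

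Let $I$ be the disjoint union of the sets $\oG/Z$ for $Z\in\ZZ$. Given $\gamma Z\in I$, let $U(\gamma Z)$ be the smallest convex subcomplex of $W$ containing every vertex whose shadows all lie within distance $R$ of $\gamma Z$. It contains $\gamma o$. These subcomplexes cover $W$, and $U(\gamma Z)=\gamma U(Z)$.

\begin{claim}
\label{claim: hull}
There is $R'$ such that the shadows of every vertex of $U(\gamma Z)$ lie within distance $R'$ of $\gamma Z$.
\end{claim}
\begin{proof}
We may assume that $\gamma=1$. The $i$th shadow of $w$ is at bounded distance from $Z$ if and only if $w_i$ is at bounded distance from $\iota_i(Z)$. The group $\iota_i(Z)$ is a centraliser, hence convex-cocompact. So each bounded neighbourhood of it in $X$ lies in a convex set $Y_i$ which is still at bounded distance from $\iota_i(Z)$. The set $M\cap\prod_iY_i$ is convex in $M$, and for suitable $Y_i$ it therefore contains all vertices of $U(Z)$.
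\end{proof}

Let $\NN$ be the nerve of the cover. Its simplices are the finite non-empty sets $\eta\subseteq I$ for which $U_\eta=\bigcap_{\xi\in\eta}U(\xi)$ is non-empty.

\begin{claim}
\label{claim: nerve}
The action of $\oG$ on $\NN$ has finitely many orbits of simplices and finitely generated virtually abelian stabilisers. Every finite subgroup $F\leq\oG$ has a contractible fixed set in $\NN$.
\end{claim}
\begin{proof}
Let $\eta$ be a simplex, and translate it so that $1$ is a shadow of some vertex of $U_\eta$. By Claim~\ref{claim: hull}, all cosets in $\eta$ meet the ball of radius $R'$ about $1$, and only finitely many elements of $I$ do. The stabiliser of $\eta$ has a finite index subgroup fixing a vertex, and hence lying in a conjugate of some $Z\in\ZZ$.

The fixed set $\NN^F$ is the realisation of the poset of $F$-invariant simplices. If $\eta$ is such a simplex, then $U_\eta$ is a non-empty $F$-invariant convex subcomplex of $W$, and so $U_\eta\cap W^F$ is non-empty and convex.

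Now consider the sets $U_\omega\cap W^F$, where $\omega$ runs over those $F$-orbits in $I$ which are simplices. They are subcomplexes of the barycentric subdivision of $W$. They cover $W^F$, since a fixed point in $U(\xi)$ lies in all its $F$-translates. By the previous paragraph, a finite collection of them has non-empty intersection exactly when the union of the orbits is a simplex, and the intersection is then contractible. So the poset of $F$-invariant simplices is the face poset of the nerve of this cover. By the nerve theorem, $\NN^F$ is homotopy equivalent to the non-empty convex set $W^F$.
\end{proof}

\subsection{Constructing the compact complex}

The last step is a standard replacement argument; compare L\"uck--Weiermann~\cite[Proposition 5.1]{LW}.

\begin{proof}[Proof of Theorem~\ref{thm: main}(1)]
Subdivide $\NN$ and $W$ barycentrically, so that both are $\oG$-CW complexes. The complex $W$ is a classifying space for proper actions of every subgroup of $\oG$, as it is CAT(0) and the action is proper. By Claim~\ref{claim: nerve}, the product $\NN\times W$ is also a classifying space for proper actions of $\oG$. Filtering it by the skeleta of $\NN$, we see that it is built by attaching finitely many pieces
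\[ \oG\times_S(D^k\times W)\quad\text{along}\quad\oG\times_S(\partial D^k\times W) \]
one for each orbit of cells of $\NN$, where $S$ is the stabiliser of the cell.

Each $S$ is finitely generated and virtually abelian, so it acts properly and cocompactly by isometries on a Euclidean space $E_S$, which we triangulate equivariantly. Then $E_S$ is a classifying space for proper actions of $S$, and is thus $S$-homotopy equivalent to $W$. We replace $W$ by $E_S$ in one piece at a time, transporting the attaching maps along the homotopy equivalence obtained so far and making them cellular. By the equivariant gluing lemma, the result is $\oG$-homotopy equivalent to $\NN\times W$. It has finite stabilisers and finitely many orbits of cells.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABD} C.~Abbott, J.~Behrstock and M.~G.~Durham, \emph{Largest acylindrical actions and stability in hierarchically hyperbolic groups}, Trans. Amer. Math. Soc. Ser. B \textbf{8} (2021).

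\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, Doc. Math. \textbf{18} (2013).

\bibitem{AB} J.~M.~Alonso and M.~R.~Bridson, \emph{Semihyperbolic groups}, Proc. London Math. Soc. \textbf{70} (1995).

\bibitem{BHS} J.~Behrstock, M.~F.~Hagen and A.~Sisto, \emph{Hierarchically hyperbolic spaces I: curve complexes for cubical groups}, Geom. Topol. \textbf{21} (2017).

\bibitem{Bow} B.~H.~Bowditch, \emph{Uniform hyperbolicity of the curve graphs}, Pacific J. Math. \textbf{269} (2014).

\bibitem{BCV} C.~Bregman, R.~Charney and K.~Vogtmann, \emph{Finite groups of untwisted outer automorphisms of RAAGs}, arXiv:2308.09222.

\bibitem{Che} V.~Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. \textbf{24} (2000).

\bibitem{CM} D.~J.~Collins and C.~F.~Miller~III, \emph{The conjugacy problem and subgroups of finite index}, Proc. London Math. Soc. \textbf{34} (1977).

\bibitem{Cro} G.~Crowe, \emph{Conjugacy problem in virtual right-angled Artin groups}, arXiv:2412.10293.

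\bibitem{Cul} M.~Culler, \emph{Finite groups of outer automorphisms of a free group}, Contemp. Math. \textbf{33} (1984).

\bibitem{Fio} E.~Fioravanti, \emph{Coarse-median preserving automorphisms}, Geom. Topol. \textbf{28} (2024); arXiv:2101.04415.

\bibitem{FLS} E.~Fioravanti, I.~Levcovitz and M.~Sageev, \emph{Coarse cubical rigidity}, J. Topol. \textbf{17} (2024).

\bibitem{Gen} A.~Genevois, \emph{Coning-off CAT(0) cube complexes}, Ann. Inst. Fourier \textbf{71} (2021).

\bibitem{Gui} V.~Guirardel, \emph{C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem{Hag} M.~F.~Hagen, \emph{Cocompactly cubulated crystallographic groups}, J. Lond. Math. Soc. \textbf{90} (2014).

\bibitem{HW} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem{HK} S.~Hensel and D.~Kielak, \emph{Nielsen realisation for untwisted automorphisms of right-angled Artin groups}, arXiv:1410.1618.

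\bibitem{Ker} S.~P.~Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. \textbf{117} (1983).

\bibitem{Khr} D.~G.~Khramtsov, \emph{Finite groups of automorphisms of free groups}, Mat. Zametki \textbf{38} (1985).

\bibitem{LN} I.~J.~Leary and B.~E.~A.~Nucinkis, \emph{Some groups of type VF}, Invent. Math. \textbf{151} (2003).

\bibitem{LW} W.~L\"uck and M.~Weiermann, \emph{On the classifying space of the family of virtually cyclic subgroups}, Pure Appl. Math. Q. \textbf{8} (2012).

\bibitem{Rol} M.~Roller, \emph{Poc sets, median algebras and group actions}, Habilitationsschrift, Regensburg, 1998.

\bibitem{Ser} H.~Servatius, \emph{Automorphisms of graph groups}, J. Algebra \textbf{126} (1989).

\bibitem{Zim} B.~Zimmermann, \emph{\"Uber Hom\"oomorphismen $n$-dimensionaler Henkelk\"orper und endliche Erweiterungen von Schottky-Gruppen}, Comment. Math. Helv. \textbf{56} (1981).

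\end{thebibliography}

\end{document}
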